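# Independent sets in graphs excluding cycles as an induced minor

Claude

*Autonomous unpublished manuscript*

## Abstract

Dallard, Milanič, and Štorgel asked for which planar graphs $H$ the Max Weight Independent Set problem is solvable in polynomial time on $H$-induced-minor-free graphs, and noted that this is open even for cycles. We prove that, for every $t$, the problem is solvable in polynomial time on graphs with no induced cycle of length at least $t$. We prove the same for graphs with no $s$ pairwise anticomplete cycles, for every $s$, as conjectured by Bonamy et al.

The two results have no common generalization to disjoint long cycles. Assuming the Exponential Time Hypothesis, there is no $n^{o(\log n)}$-time algorithm for graphs excluding two disjoint $5$-cycles as an induced minor. Under this hypothesis, for $t\neq4$, excluding $s$ disjoint $t$-cycles therefore yields a polynomial-time algorithm exactly when $s=1$ or $t=3$.

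## 1 Introduction

### 1.1 Background

A graph $H$ is an *induced minor* of a graph $G$ if it can be obtained from $G$ by deleting vertices and contracting edges. The Max Weight Independent Set problem (MWIS) asks for a heaviest set of pairwise non-adjacent vertices in a graph with nonnegative rational vertex weights.

Dallard, Milanič, and Štorgel [14] used the tree-independence number to solve MWIS in polynomial time when $W_4$, $K_5^-$, or $K_{2,q}$ is excluded as an induced minor. They asked whether such an algorithm exists for every excluded planar graph [14, Question 8.2], and singled out paths and cycles as open cases. Bonnet and Chang [4] showed that the problem is NP-hard when the $5\times5$ grid is excluded. Czyżewska, Masařík, Pilipczuk, and Rzążewski [13] extended this to several much simpler graphs. The task that remains is to locate the boundary.

On the positive side, polynomial-time algorithms are known for $H=P_5$ [22], $H=P_6$ [18], and $H=C_5$ [1]. Longer paths have been handled under additional assumptions [7, 11, 20]. For arbitrary paths and cycles, the published algorithms take quasi-polynomial time [16, 17, 23].

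Let $sC_t$ denote the disjoint union of $s$ cycles of length $t$. Bonamy et al. [3] gave a quasi-polynomial-time algorithm for $H=sC_3$ and conjectured that a polynomial-time one exists; see also [10]. For general $sC_t$, a quasi-polynomial-time approximation scheme is known [5].

### 1.2 Our results

#### 1.2.1 Algorithms and a lower bound

Our main result settles the case of a cycle.

**Theorem 1.1.** *For every $t\ge3$, MWIS is solvable in polynomial time on $C_t$-induced-minor-free graphs.*

These are the graphs with no induced cycle of length at least $t$. They include all $P_{t-1}$-free graphs. We also confirm the conjecture from [3].

**Theorem 1.2.** *For every $s\ge1$, MWIS is solvable in polynomial time on $sC_3$-induced-minor-free graphs.*

Excluding two longer cycles is different.

**Theorem 1.3.** *Unless the Exponential Time Hypothesis (ETH) fails, the independence number of an $n$-vertex $2C_5$-induced-minor-free graph cannot be computed in time $n^{o(\log n)}$.*

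Together, the three theorems give a dichotomy.

**Corollary 1.4.** *Assume ETH, and let $s\ge1$ and $t\ge3$ with $t\ne4$. Then MWIS is solvable in polynomial time on $sC_t$-induced-minor-free graphs if and only if $s=1$ or $t=3$.*

The case $t=4$, $s\ge2$ remains open. Our proofs of Theorems 1.1 and 1.2 use compactness arguments and give no explicit exponent.

#### 1.2.2 Further implications

Theorem 1.1 extends to the Max Weight Independent Packing problem studied in [14], and hence to Max Weight Induced Matching. Indeed, packing a given family of connected subgraphs amounts to MWIS in the graph recording which of them touch. This graph has no induced cycle of length at least $t\geq 5$ if the input graph has none [17].

We also show that the graphs in Theorems 1.1 and 1.2 have the clique–stable set separation property of [6]: polynomially many vertex bipartitions separate every clique from every independent set disjoint from it (Theorem 4.4).

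### 1.3 Overview of our methodology

Both classes contain graphs of arbitrarily large tree-independence number. We therefore let the separators depend on an optimal solution $I$, as in the container method [1, 8]. Our separators are covered by sets that avoid $I$ and are defined by a formula of bounded length with a few vertices as parameters. There are only polynomially many such sets.

**First step: hitting sets.** A family of small connected sets, none inside $I$, either has many pairwise anticomplete members or is hit by a definable set avoiding $I$ (Theorem 5.1). The model is a lemma of Hajebi and Spirkl [20, Lemma 6.2], which gives hitting sets of bounded independence number when a biclique is excluded.

The main difficulty is that our graphs may contain every split graph, so bounded $\varepsilon$-nets need not exist. We measure a set by the length of the description needed to separate it from an obstacle. A moderately complex part of the set can be guessed, and then used to recognize the vertices adjacent to almost all of it.

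This step borrows the greedy embedding of Erdős and Hajnal [15], the path argument of Gyárfás [19] in its version for long holes [9], and the use of subadditive weights as in [12].

**Second step: forgetting separators.** A recursion that remembered all its separators would take superpolynomial time. We keep only a stack of nested connected sets dominating the current boundary. When the stack gets deep, the absence of long holes gives the oldest part of the boundary a new, short description.

**The lower bound.** We combine the dense columns of Bonnet and Chang [4] with an interleaving pattern like that of the graphs of logarithmic treewidth in [3].

### 1.4 Organization of the paper

Section 2 contains the preliminaries, and Section 3 two tools for finding anticomplete sets. Section 4 proves the separation results. Section 5 derives the hitting theorems and Theorem 1.2. Theorems 1.1 and 1.3 are proved in Sections 6 and 7. Section 8 lists open questions.

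## 2 Preliminaries

### 2.1 General notation and definitions

We write $N(X)$ and $N[X]$ for the open and closed neighborhoods of $X$, and identify a vertex with its singleton. Two sets are *anticomplete* if they are disjoint and no edge joins them; otherwise they *touch*. A *connected set* is a nonempty set inducing a connected subgraph. The components of a set $X$ are those of $G[X]$. A set *hits* a family if it meets every member. For a family $\mathcal F$, we write $\mathcal F[U]$ for the members contained in $U$.

In Sections 2–6 we fix $t\ge5$, and all constants may depend on $t$. A *long hole* is an induced cycle of length at least $t$. We use two hereditary classes:

- $\mathcal L$ consists of the graphs with no long hole;
- $\mathcal G$ consists of $\mathcal L$ and the graphs with no $t$ pairwise anticomplete cycles.

No graph in $\mathcal G$ contains $t$ pairwise anticomplete long holes. To exhibit a long hole, it suffices to find at least $t$ disjoint connected sets that touch exactly when they are cyclically consecutive.

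Let $J$ be an independent set. Connected sets are *$J$-scattered* if they are pairwise anticomplete and no vertex of $J$ touches two of them. A set $W$ disjoint from $J$ is *$k$-clustered* with respect to $J$ if no $k$ of its vertices are $J$-scattered.

A *submeasure* is a monotone, subadditive set function that vanishes on the empty set.

### 2.2 Definable sets

Fix a linear order on $V(G)$. We use first-order formulas with equality, order, and adjacency. We also allow the construct "$x$ and $y$ lie in the same component of $\{u:\varphi(u)\}$".

The *complexity* of $X\subseteq V(G)$ is the least length of a formula that defines $X$, with vertices allowed as parameters. For fixed $\ell$, all sets of complexity at most $\ell$ can be listed in polynomial time. Boolean operations, neighborhoods, components, and intersection with an interval of the order all preserve bounded complexity.

For disjoint sets $A$ and $B$, let $\kappa(A\mid B)$ be the least total complexity of a family of sets that cover $A$ and avoid $B$. This is a submeasure in $A$, is monotone in $B$, and is bounded on singletons $A$. It is bounded if and only if one set of bounded complexity contains $A$ and avoids $B$. In particular, $\kappa(A\mid B)$ and $\kappa(B\mid A)$ are bounded in terms of each other.

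### 2.3 Sequences of graphs

Several proofs consider a sequence of counterexamples. Every object is then a sequence, constants are independent of the term, and statements refer to all sufficiently late terms. We pass to subsequences freely, so each quantity we examine is either bounded or tends to infinity.

A set is *cheap* if its complexity is bounded. A *size* is a sequence of submeasures whose values on singletons are bounded by a constant. A set is *large* if its size tends to infinity, and *negligible* if its size is bounded. A bound is *uniform* if one constant serves all the sets under consideration.

Suppose a large set is an ordered union of uniformly negligible parts. Accumulating parts greedily cuts it into any constant number of large intervals.

### 2.4 Dominated separators

**Lemma 2.1.** *Let $G\in\mathcal L$, and let $Q$ be an induced path with at least $t$ vertices. No connected set anticomplete to the interior of $Q$ contains neighbors of both ends of $Q$.*

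*Proof.* A shortest path between the ends through such a set would complete $Q$ to a long hole. ∎

**Lemma 2.2.** *There is a constant $p_0$ such that, for every family $\mathcal B$ of pairwise intersecting connected sets in a graph $G\in\mathcal G$, some set $N[P]$ with $|P|\le p_0$ hits $\mathcal B$. If $G\in\mathcal L$, we can take $P$ to be an induced path with at most $t$ vertices.*

*Proof.* Ahn, Gollin, Huynh, and Kwon [2] proved that a graph with no $t$ pairwise anticomplete cycles has a set $X$ of $O(t\log t)$ vertices such that $G-N[X]$ is a forest. The members of $\mathcal B$ inside this forest have a common vertex. This handles the graphs outside $\mathcal L$.

Let $G\in\mathcal L$, and suppose that no path works. For an induced path $Q$ with at most $t$ vertices, possibly empty, let $M(Q)$ be the unique component of $G-N[Q]$ containing a member of $\mathcal B$. We construct an infinite induced path $q_1q_2\cdots$. Put $M_j=M(q_{j-t+1}\cdots q_{j-1})$, omitting nonpositive indices. We maintain that $q_j$ has a neighbor in $M_j$ and that no earlier vertex does.

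Start with any $q_1\in M(\emptyset)$. Given $q_j$, the set $M'=M(q_{j-t+1}\cdots q_j)$ is a component of $M_j\setminus N[q_j]$. Since $M_j$ is connected, some $q_{j+1}\in M_j\cap N(q_j)$ has a neighbor in $M'\subseteq M_{j+1}$. Suppose one of $q_1,\dots,q_j$ has a neighbor in $M_{j+1}$, and let $q_i$ be the last such vertex. Then $i\le j-t+1$, and $q_i\cdots q_{j+1}$ contradicts Lemma 2.1. ∎

**Lemma 2.3.** *For every $r$ there are $\varepsilon,\delta>0$ and $p$ with the following property. Let $\tau$ be a submeasure on a family $\mathcal F$ of connected sets in $G\in\mathcal G$. Suppose that $\tau(\mathcal F)=1$ and that the members touching any one vertex have measure at most $\varepsilon$. Then, for some $P$ with $|P|\le p$, the set $V(G)\setminus N[P]$ has a partition into pairwise anticomplete sets $U_1,\dots,U_r$, each of complexity at most $p$ and with $\tau(\mathcal F[U_i])\ge\delta$.*

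*Proof.* It suffices to treat $r=2$ and then iterate inside one part. Take $\delta=1/10$ and $\varepsilon=\delta/p_0$, and let $|P|\le p_0$. The members avoiding $N[P]$ have measure at least $9/10$.

If every component of $G-N[P]$ carries measure less than $\delta$, order the components by their least vertices and split off a shortest initial segment carrying at least $\delta$. If one component and the union of the others both carry at least $\delta$, use these two sets.

Otherwise some component $M(P)$ satisfies $\tau(\mathcal F\setminus\mathcal F[M(P)])<1/5$. If this happens for every $P$, the sets $M(P)$ pairwise intersect. Lemma 2.2 then gives a $P$ such that $N[P]$ meets $M(P)$, which is absurd. ∎

## 3 Anticomplete families

### 3.1 Nets

The first lemma replaces the $\varepsilon$-net theorem.

**Lemma 3.1.** *For every $\varepsilon>0$ there are integers $s$, $g$, and $r\ge1/\varepsilon$ with the following property. In a graph $G\in\mathcal G$, let:*

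- *$\mathcal W_1,\dots,\mathcal W_r$ be families of connected sets, with members of different families anticomplete;*
- *$Y=Y_1\cup\dots\cup Y_g$, where no edge joins $Y_i$ to $Y_j$ for $i\ne j$;*
- *$O_1,\dots,O_r$ be pairwise disjoint subsets of $Y$.*

*Suppose that for each $i$ and each $T\subseteq Y\setminus O_i$ with $|T|\le s$, some member of $\mathcal W_i$ is anticomplete to $T$. Then there are an index $j$ and a probability distribution, giving each $\mathcal W_i$ probability $1/r$, such that every vertex of $Y_j$ touches a random member with probability at most $\varepsilon$.*

*Proof.* Choose $s$, then $g$, then $r$ sufficiently large, and suppose the conclusion fails. By the minimax theorem, each $Y_j$ carries a distribution $\mu_j$ with
$$\frac1r\sum_i\min_{F\in\mathcal W_i}\mu_j(N[F])>\varepsilon .$$
The average $\mu$ of the $\mu_j$ satisfies the same inequality. Thus, for at least $\varepsilon r/2$ indices $i$, all $F\in\mathcal W_i$ have $\mu(N[F])\ge\varepsilon/2$. At most $g$ of these indices have $\mu(O_i)>1/g$. Assign distinct remaining indices $i(ab)$ to the pairs $ab$ of $\{1,\dots,s\}$.

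Sample $y_1,\dots,y_s$ independently from $\mu$. Let $F_{ab}$ be the first member of $\mathcal W_{i(ab)}$, in a fixed order, that is anticomplete to $\{y_c:c\ne a,b\}\setminus O_{i(ab)}$. Call $ab$ *good* if $F_{ab}$ touches both $y_a$ and $y_b$. Since $F_{ab}$ is independent of these two samples, this has probability at least $\varepsilon^2/4$.

With probability at least $1-2s^3/g\ge1-\varepsilon^2/8$, the samples are pairwise non-adjacent and avoid all the sets $O_{i(ab)}$. Some such outcome therefore has at least $\frac{\varepsilon^2}8\binom s2$ good pairs. By the Kővári–Sós–Turán theorem, these pairs contain $t$ disjoint cycles of length $2t$.

The vertices $y_a$ on these cycles are distinct, since they touch different sets $F_{ab}$. None lies in such a set, since each touches two anticomplete ones. We obtain $t$ pairwise anticomplete long holes, a contradiction. ∎

**Corollary 3.2.** *For every $k$ there are $r$ and $s$ such that the following holds. If the hypotheses of Lemma 3.1 hold with all $Y_j$ equal to an independent set $J$, then $\bigcup_i\mathcal W_i$ has $k$ members that are $J$-scattered.*

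*Proof.* Choose $R$ so that every graph on $R$ vertices has an independent set of size $k$ or a clique of size $t^2$. Apply Lemma 3.1 with $\varepsilon=1/(2R^3)$.

For each pair of members touched by a common vertex of $J$, fix one such vertex. Sample $R$ members independently. With positive probability they come from distinct families, and no vertex fixed for a sampled pair touches a third sample. If $t^2$ samples pairwise had a fixed vertex, we would obtain $t$ pairwise anticomplete long holes. Hence some $k$ samples are $J$-scattered. ∎

### 3.2 Refining a system of blocks

Fix $s$. An *object* is a connected set $F$ with at most $s$ vertices, listed as $F(1),\dots,F(s)$ with repetitions allowed. Consider a sequence of graphs in $\mathcal G$ and a size $\tau$ on families of objects.

A *system* is a list $\mathcal F_1,\dots,\mathcal F_b$ of large families, called *blocks*. To *refine* it is to pass to a subsequence and replace each block by a large subfamily.

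A system is *permeable* if the following holds for every refinement, every $i$, and every constant $\theta$. The $i$th block can be refined further so that, for each vertex $w$ of each of its objects and each $j\ne i$, the objects of the $j$th block anticomplete to $w$ have size at least $\theta$.

**Lemma 3.3.** *For all $s$ and $r$ there is $b$ such that every permeable system of $b$ blocks has a refinement in which $r$ blocks are pairwise anticomplete. For $s=1$, the same holds if blocks and refinements are required to be cheap throughout.*

*Proof.* Let $i,j,l$ be distinct indices and $a,a'\le s$. Call $(i,a;j,l,a')$ *settled* if there is a constant $h$ such that, for every $F\in\mathcal F_i$, the family
$$\{F'\in\mathcal F_u:F'(a')\in N(F(a))\}$$
has size at most $h$ for $u=j$ or for $u=l$. Refining preserves this property. Pass to a refinement with the most settled tuples. Unsettled tuples then remain unsettled in every further refinement.

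By Ramsey's theorem, there is an index set $\Lambda$, as large as we wish, on which being settled depends only on $a$, $a'$, and the relative order of $i,j,l$. We claim that all tuples in $\Lambda$ with $i<j<l$ are settled.

Suppose this fails for some $a,a'$. Label the edges of $tC_t$ by the first $t^2$ indices of $\Lambda$, and its vertices by the next $t^2$. Process the edges in turn. For an edge $jl$ with label $i$, there is a vertex $x_i=F(a)$, with $F\in\mathcal F_i$, such that:

- in $\mathcal F_j$ and $\mathcal F_l$, the objects $F'$ with $F'(a')\in N(x_i)$ form large families;
- in every block other than $\mathcal F_i,\mathcal F_j,\mathcal F_l$, the objects anticomplete to $x_i$ form a large family.

Indeed, otherwise there is a constant $h$ such that, for each candidate $x_i$, one of these families has size at most $h$. Permeability with $\theta=h+1$ would then settle the tuple. Refine the blocks to these families.

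Next process the vertices $j$ of $tC_t$. By permeability, choose $y_j=F(a')$ with $F\in\mathcal F_j$ so that the objects anticomplete to $y_j$ form a large family in every other block, and refine again. The vertices $x_i$ and $y_j$ induce a subdivision of $tC_t$, a contradiction. This proves the claim. The same argument applies when $i>j>l$.

Let $U$ be the union of all objects in the blocks indexed by $\Lambda$. For $x\in U$, the objects touching $x$ are now uniformly negligible in all but at most $2s+1$ of these blocks. Put $\theta=\min_{i\in\Lambda}\tau(\mathcal F_i)$ and
$$\mu(\mathcal A)=\sum_{i\in\Lambda}\min\{1,\tau(\mathcal A\cap\mathcal F_i)/\theta\}.$$
This submeasure has total value $|\Lambda|$. The objects touching any one vertex of $U$ have measure at most $2s+2$.

For sufficiently large $|\Lambda|$, Lemma 2.3 in $G[U]$ gives $r$ pairwise anticomplete sets, each carrying measure at least $r+1$. Each of them contains large subfamilies of at least $r$ blocks, so we can assign distinct blocks to them.

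When $s=1$, all the operations above preserve cheapness. ∎

## 4 Definable separators

### 4.1 Blocks with controlled neighborhoods

Consider a sequence of graphs in $\mathcal G$.

**Lemma 4.1.** *For every $k$ there is $b=b(k)$ with the following property. Let $K$ be $k$-clustered with respect to an independent set $J$, and let $c=\kappa(\,\cdot\mid K)$. Let $A$ be disjoint from $K$, and let $Z_1,\dots,Z_b$ be cheap. Suppose that:*

1. *for $i\ne j$ and $w\in A\cap Z_i$, the set $(N(w)\cap Z_j)\setminus K$ is contained in $A$ and has uniformly bounded complexity;*
2. *there are disjoint sets $O_1,\dots,O_b\subseteq J$ such that $c(N(z)\cap A\cap Z_i)$ is uniformly bounded for $z\in J\setminus O_i$.*

*Then the values $c(A\cap Z_i)$ do not all tend to infinity.*

*Proof.* Suppose they do, and use the size $\tau(X)=c(X\cap A)$. We show that the system $Z_1,\dots,Z_b$ is permeable, in the cheap version. Let $\ell$ be the bound in (1). Take any cheap refinement, still denoted $Z_j$, an index $i$, and a constant $\theta$.

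Let $\theta'$ be a constant to be chosen. For $j\ne i$, let $Y_j$ be the shortest initial segment of $Z_j$ with $\tau(Y_j)\ge\theta'$. Its complexity is bounded independently of $\theta'$. Since $\tau(Y_j)$ is bounded, there is a cheap set $T_j$ with
$$A\cap Y_j\subseteq T_j\subseteq Y_j\setminus K.$$

Let $Z_i'$ consist of those $w\in Z_i$ for which, for every $j\ne i$, some set $X$ of complexity at most $\ell$ satisfies
$$N(w)\cap T_j\subseteq X\cap Y_j\subseteq T_j .$$
The set $Z_i'$ is cheap, because this condition quantifies only over finitely many formulas and their parameters. By (1), it contains $A\cap Z_i$, so it is large.

For $w\in Z_i'$, the set $X\cap Y_j$ avoids $K$ and covers $N(w)\cap A\cap Y_j$. Hence $\tau(N[w]\cap Y_j)$ is bounded independently of $\theta'$. For sufficiently large $\theta'$, we get $\tau(Z_j\setminus N[w])\ge\theta$, as required.

Take $r,s$ from Corollary 3.2. Lemma 3.3 gives $r$ pairwise anticomplete cheap large blocks $Z_i''$. For $T\subseteq J\setminus O_i$ with $|T|\le s$, the set $Z_i''\setminus N[T]$ is cheap, and it is large by (2). It must therefore meet $K$. Corollary 3.2 now gives $k$ vertices of $K$ that are $J$-scattered, a contradiction. ∎

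### 4.2 Anticomplete pairs

**Theorem 4.2.** *In a sequence of graphs from $\mathcal G$, let $I$ be an independent set and $\sigma$ a size on its subsets with $\sigma(I)\to\infty$. Along a subsequence, there are two anticomplete cheap sets, each containing a large subset of $I$.*

*Proof.* Suppose not. Let $m$ be a sufficiently large constant depending only on $t$. Among $m$ pairwise non-adjacent vertices, the *private neighborhood* of a vertex consists of its neighbors in $I$ that are adjacent to none of the others.

**Case 1: there are $m$ pairwise non-adjacent vertices $v_1,\dots,v_m$ with large private neighborhoods.**

Put $Z_i=N(v_i)\setminus\bigcup_{j\ne i}N[v_j]$ and $B_i=I\cap Z_i$. A refinement replaces each $Z_i$ by a cheap subset for which $B_i$ stays large.

For distinct $i,j\notin S$, call $(i,j;S)$ *settled* if there is a constant $h$ such that every $w\in Z_i$ with a neighbor in $B_j$ satisfies $\sigma(B_l\setminus N(w))\le h$ for some $l\in S$. Choose a refinement with the most settled triples. If $(i,j;S)$ is unsettled, then in every further refinement some $w\in Z_i$ has a neighbor in $B_j$ and leaves $B_l\setminus N(w)$ large for all $l\in S$.

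*Claim. Every sequence of $2t$ distinct indices has consecutive terms $i,j$ such that $(i,j;S)$ is settled, where $S$ consists of the other terms.*

Suppose the sequence $1,\dots,2t$ is a counterexample. A *move at $i$* chooses $w_i\in Z_i$ as above, with a neighbor $z_{i+1}\in B_{i+1}$. It then deletes $N[\{w_i,z_{i+1}\}]$ from all blocks of the sequence other than $Z_i$ and $Z_{i+1}$.

If the graphs have no $t$ pairwise anticomplete cycles, make two moves at each odd $i$, removing the first $w_i$ from $Z_i$ in between. The chosen vertices, together with $v_i$ and $v_{i+1}$, contain a cycle. These $t$ cycles are pairwise anticomplete, a contradiction.

If the graphs are in $\mathcal L$, make moves at $1,\dots,2t-1$. Give $v_i,w_i,z_i$ level $i$. These vertices form a connected set in which adjacent vertices differ in level by at most one. An induced path from $v_1$ to $v_{2t}$ in this set has a subpath with at least $t$ vertices whose interior $Q$ lies in levels $3,\dots,2t-2$ and whose ends have levels $2$ and $2t-1$.

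By Lemma 2.1, the vertices $v_1$ and $v_{2t}$ lie in different components of $G-N[Q]$. These components are cheap and contain the final sets $B_1$ and $B_{2t}$, respectively. This contradicts our assumption and proves the claim.

Color each set of $2t$ indices by two positions supplied by the claim, one for its increasing order and one for its decreasing order. Ramsey's theorem gives a homogeneous set of $4t+b(4t+1)+1$ indices. Let $S$ consist of its first $2t$ and last $2t$ indices, and let $M$ be the rest. Any distinct $i,j\in M$ extend to a monotone sequence, using indices from $S$, in which they occupy the prescribed position. Thus $(i,j;S)$ is settled. Let $h$ be a common constant for these triples, and put
$$K=\{w:\sigma(B_l\setminus N(w))\le h\text{ for some }l\in S\}.$$

This set avoids $I$. Two of its vertices with the same $l$ have a common neighbor in $B_l$, so $K$ is $(4t+1)$-clustered with respect to $I$. Moreover, $Z_i\setminus K$ is anticomplete to $B_j$ for distinct $i,j\in M$.

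Apply Lemma 4.1 with $J=I$, $A=\bigcup_{i\in M}B_i$, and all $O_i$ empty. It shows that $\kappa(B_i\mid K)$ is bounded for at least two indices $i,j\in M$. Choose cheap sets with $B_i\subseteq T_i\subseteq Z_i\setminus K$ and $B_j\subseteq T_j\subseteq Z_j\setminus K$. Then $T_i\setminus N[T_j]$ and $T_j$ form the required pair.

**Case 2: otherwise.** There is then a constant $\theta_0$ such that, for every $J\subseteq I$,
$$\{w:\sigma(N(w)\cap J)>\theta_0\}\ \text{ is $m$-clustered with respect to }J. \tag{1}$$
Call $\sigma(N(w)\cap I)$ the *load* of $w$. Let $\theta_1$ be a sufficiently large constant, and let $K$ be the set of vertices of load greater than $\theta_1$. Put $c=\kappa(\,\cdot\mid K)$ and $b=b(m)$. We apply Lemma 2.3 twice.

First apply it in $G-K$, with the measure $\sigma$ on the vertices of $I$. After deleting $N[P_1]$ for a bounded set $P_1$, this partitions the rest of $G-K$ into many pairwise anticomplete parts, each containing a large subset of $I$. By (1) and Corollary 3.2, for one part $U$ there is a bounded set $T\subseteq I$ such that $N(T)$ contains all vertices of $U$ of load greater than $\theta_0$. Put $U^*=U\setminus N(T)$.

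Now apply Lemma 2.3 in $G[U^*\cup I]$, with $\sigma$ restricted to $U^*\cap I$. We obtain a set $P_2$ and pairwise anticomplete parts $\Gamma_1,\dots,\Gamma_{b+1}$. Define
$$J=I\setminus N[P_2],\qquad Z=V(G)\setminus\bigl(N[P_1]\cup N(T)\cup N[P_2]\bigr),\qquad L_i=\Gamma_i\cap U^*.$$
The set $Z$ is cheap. Each $L_i$ is a union of components of $Z\setminus K$ and contains a large subset of $I$. Every vertex of $J$ lies in one of the $\Gamma_i$.

The vertices of $P_2$ have load at most $\theta_0$, and the bound on $|P_2|$ does not depend on $\theta_1$. We may therefore choose $\theta_1\ge\theta_0+\sigma(I\cap N[P_2])$. By (1), the set $K$ is then $m$-clustered with respect to $J$.

Call $i$ *wild* if $c(N(w_i)\cap L_i)\to\infty$ for some $w_i\in\Gamma_i$. Suppose $b$ indices are wild. For these indices take
$$Z_i=Z\cap N(w_i),\qquad A=\bigcup_i(Z_i\cap L_i),\qquad O_i=J\cap\Gamma_i .$$
The sets in both conditions of Lemma 4.1 are empty, so we contradict that lemma. Hence two indices, say $1$ and $2$, are not wild.

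Fix $i\in\{1,2\}$. For $w\in L_i$, the set $(N(w)\cap Z)\setminus K=N(w)\cap L_i$ has a cover of uniformly bounded complexity avoiding $K$. Intersecting that cover with $N(w)\cap Z$ recovers the set exactly. Also, $c(N(z)\cap L_i)$ is uniformly bounded for $z\in J$.

If $c(L_i)\to\infty$, cut $Z$ into $b$ intervals, each meeting $L_i$ in a set whose $c$-value tends to infinity. This contradicts Lemma 4.1 with $A=L_i$. So some cheap set $Z'\subseteq Z\setminus K$ contains $L_1\cup L_2$.

Both $L_1$ and $L_2$ are unions of components of $Z'$. If one component contains a large subset of $I$, then it and its complement in $Z'$ form the required pair. Otherwise, order the components by their least vertices and cut them into two intervals, each containing a large subset of $I$. ∎

### 4.3 Consequences

From now on, $I$ denotes an independent set of $G$, and the *cost* of $W\subseteq V(G)\setminus I$ is $\kappa(W\mid I)$.

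**Corollary 4.3.** *For all $r$ and $s$ there is $d$ such that, in a graph from $\mathcal G$, every set of cost greater than $d$ has $r$ pairwise anticomplete subsets of cost greater than $s$.*

*Proof.* Take a sequence of counterexamples $W$ with cost tending to infinity, and put $\sigma=\kappa(\,\cdot\mid W)$. Then $\sigma(I)\to\infty$. Repeated use of Theorem 4.2, inside the cheap sets already found, gives pairwise anticomplete cheap sets $Z_1,\dots,Z_r$ with $\sigma(I\cap Z_i)\to\infty$.

If a cheap set $X$ contained $W\cap Z_i$ and avoided $I$, then $Z_i\setminus X$ would bound $\sigma(I\cap Z_i)$. Hence the cost of every $W\cap Z_i$ tends to infinity. ∎

**Theorem 4.4.** *In a graph from $\mathcal G$, every set that is $k$-clustered with respect to $I$ has cost bounded in terms of $k$. In particular, $\mathcal G$ has the clique–stable set separation property.*

*Proof.* For a bounded set $T\subseteq I$, the set $N(T)$ has bounded cost. So if the cost of the given set is large enough, the subsets supplied by Corollary 4.3 satisfy the hypothesis of Corollary 3.2, a contradiction. A clique disjoint from $I$ is $2$-clustered, which gives the last assertion. ∎

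**Lemma 4.5.** *There is a constant $q$ with the following property. Let $G\in\mathcal L$, and let $B_1,\dots,B_q$ be pairwise anticomplete connected sets, all anticomplete to $I$. Then $\bigcap_iN(B_i)$ has bounded cost.*

*Proof.* Take $s,g,r$ from Lemma 3.1 for $\varepsilon=1/(2t^3)$, and let $q=gt$. Group the sets $B_i$ into unions $Y_1,\dots,Y_g$ of $t$ sets each. For a bounded set $T\subseteq Y$, the set $N[T]$ avoids $I$ and has bounded cost. If the conclusion fails, Corollary 4.3 thus supplies the hypothesis of Lemma 3.1. Say the resulting $Y_j$ is $B_1\cup\dots\cup B_t$.

Sample $w_1,\dots,w_t$ independently from the resulting distribution. If $w_a$ and $w_{a+1}$ are distinct and non-adjacent, join them by a fixed shortest path through $B_a$, with indices taken modulo $t$. By Lemma 2.1, applied with another $B_i$, this path has fewer than $t$ vertices.

With positive probability, the samples come from distinct families and no path has an interior vertex adjacent to a third sample. The paths then form a long hole. ∎

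## 5 Hitting connected sets

### 5.1 Sets of bounded size

**Theorem 5.1.** *For all $s$ and $k$ there is $d$ with the following property. Let $\mathcal F$ be a family of connected sets in $G\in\mathcal G$, each with at most $s$ vertices and not contained in $I$. Then either a set of cost at most $d$ hits $\mathcal F$, or $\mathcal F$ has $k$ members that are $I$-scattered.*

*Proof.* For $\mathcal A\subseteq\mathcal F$, let $\tau(\mathcal A)$ be the least cost of a set hitting $\mathcal A$. In a sequence of counterexamples, $\tau$ is a size and $\mathcal F$ is large. Every member touching a vertex $z\in I$ meets $N(z)$, so these members form a uniformly negligible family.

Let $\mathcal A$ be large and $\theta$ a constant. Let $K$ consist of the vertices $w$ for which the members of $\mathcal A$ anticomplete to $w$ have size less than $\theta$. Then $K$ avoids $I$.

Suppose that $U\subseteq K$ consists of $s+1$ vertices that are $I$-scattered. Let $X$ consist of $U$ and all vertices with two neighbors in $U$. It avoids $I$ and has bounded cost. Every member avoiding $X$ is anticomplete to some vertex of $U$, so $\tau(\mathcal A)$ is bounded, a contradiction. Thus $K$ is $(s+1)$-clustered, and Theorem 4.4 bounds its cost.

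A system consisting of copies of $\mathcal F$ is therefore permeable: remove from one block the members meeting the sets $K$ defined by the other blocks. Lemma 3.3 gives any prescribed number of pairwise anticomplete large subfamilies. Each has a member anticomplete to any given bounded subset of $I$. Corollary 3.2 completes the proof. ∎

*Proof of Theorem 1.2.* Take $t\ge\max\{5,s\}$, and let $I$ be an optimal solution. Apply Theorem 5.1 with $k=s$ to the vertex sets of all $4$-cycles, induced or not. Some set $X$ of bounded complexity avoids $I$ and hits all these cycles.

Bonamy et al. [3] proved that $n$-vertex $sC_3$-induced-minor-free graphs with no $K_{2,2}$ subgraph have treewidth $O_s(\log n)$. MWIS is solvable in polynomial time on graphs of logarithmic treewidth. We list all sets $X$ within the complexity bound, solve the problem on $G-X$ whenever it has no $4$-cycle, and return the best solution. ∎

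### 5.2 Sets of arbitrary size

For anticomplete connected sets $A$ and $B$, an *$A$–$B$ link* is an induced path outside $A\cup B$ whose first vertex is its only vertex in $N(A)$ and whose last vertex is its only vertex in $N(B)$.

**Lemma 5.2.** *If $G\in\mathcal L$, a set of bounded cost hits all $A$–$B$ links with at least $t$ vertices.*

*Proof.* By Theorem 5.1, it suffices to show that the initial $t$-vertex segments $Q,Q'$ of any two such links $R,R'$ touch. Suppose they are anticomplete.

If $R'$ is anticomplete to $Q$, then the connected set $A\cup R'\cup B\cup(R\setminus Q)$ contradicts Lemma 2.1 for $Q$. Otherwise, let $u$ be the first vertex of $R'$ touching $Q$. The initial segment of $R'$ ending at $u$ has more than $t$ vertices. Together with $A\cup Q$, it contradicts Lemma 2.1. ∎

**Theorem 5.3.** *Let $\mathcal B$ be a family of pairwise intersecting connected sets in $G\in\mathcal L$, none contained in $I$. Then a set of bounded cost hits $\mathcal B$.*

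*Proof.* The sets to be deleted below avoid $I$ and have costs bounded in terms of $t$. Suppose that no set within these bounds hits $\mathcal B$.

For such a set $X$, let $M(X)$ be the component of $G-X$ containing the members that avoid $X$. It has at least two vertices, as otherwise adding it to $X$ would hit $\mathcal B$. By Lemma 2.2, there is a connected set $P(X)\subseteq M(X)$, with between $2$ and $t$ vertices, that touches all these members.

Put $R=t^3+3$, and let $d$ be given by Theorem 5.1 for $s=t$ and $k=R$. The family of sets $P(X)$, over all $X$ of cost at most $d$, is hit by no set of cost at most $d$. It therefore has $I$-scattered members $P_i=P(X_i)$, for $1\le i\le R$.

Let $X^*$ consist of the sets $X_i$, $P_i\setminus I$, and $N(P_i\cap I)$, together with all vertices touching two of the $P_i$. It avoids $I$ and has bounded cost. Let $\mathcal T$ consist of the connected sets with at most $(R+1)t$ vertices that avoid $X^*\cup\bigcup_iP_i$ and touch every $P_i$. None is contained in $I$.

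Suppose $T_1,\dots,T_t\in\mathcal T$ are pairwise anticomplete. For each $j$ and distinct $a,a'$, fix a $P_a$–$P_{a'}$ link in $T_j$. Lemma 2.1, applied with $P_a\cup P_{a'}$ and another $T_{j'}$, shows that it has fewer than $t$ vertices. It thus touches fewer than $t$ of the $P_i$.

Choose distinct indices $a_1,\dots,a_t$ at random, and join $P_{a_j}$ to $P_{a_{j+1}}$ cyclically by the link in $T_j$. The probability that some link touches a third chosen $P_i$ is at most $t^3/(R-2)<1$. So $G$ has a long hole, a contradiction.

By Theorem 5.1, some $X\supseteq X^*$ of bounded cost hits $\mathcal T$. Put $P=P(X)$. The set $M(X)$ avoids every $P_i$, since the vertices of $P_i$ are deleted or isolated in $G-X$. For each $P_i$ anticomplete to $P$, Lemma 5.2 gives a set of bounded cost hitting all $P_i$–$P$ links with at least $t$ vertices.

Some member of $\mathcal B$ avoids these sets and $X$. It lies in $M(X)$ and touches $P$ and every $P_i$. It therefore contains a $P_i$–$P$ link with fewer than $t$ vertices whenever $P_i$ is anticomplete to $P$. The union of $P$ and these links is a member of $\mathcal T$ avoiding $X$, a contradiction. ∎

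**Corollary 5.4.** *Let $C$ be a connected set in $G\in\mathcal L$. Let $\mathcal D$ be a family of connected subsets of $C$, each with at least two vertices, that is closed under taking connected supersets in $C$. For every $m$, there is $X\subseteq C\setminus I$, of cost bounded in terms of $m$, such that the number of components of $C\setminus X$ in $\mathcal D$ is zero or greater than $m$.*

*Proof.* Let $d$ be the bound in Theorem 5.3. We claim that every connected $C'\subseteq C$ has a subset $X$ of cost at most $2d$ such that the number of components of $C'\setminus X$ in $\mathcal D$ is not one.

Otherwise, denote the unique such component by $\beta(X)$. For $X,X'$ of cost at most $d$, both $\beta(X)$ and $\beta(X')$ contain $\beta(X\cup X')$. Theorem 5.3 then gives a set $X\subseteq C'$ of cost at most $d$ meeting $\beta(X)$, which is absurd.

Starting from $C$, split a component in $\mathcal D$ into at least two such components, at cost at most $2d$, for as long as this is possible and their number is at most $m$. If their number exceeds $m$, we are done. Otherwise, the claim lets us eliminate each of them. The total cost is at most $4md$. ∎

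## 6 $C_t$-induced-minor-free graphs

### 6.1 Configurations

Let $G\in\mathcal L$, and let $I$ be a maximal independent set. A *region* is a connected set $C$ with $N(C)\cap I=\emptyset$. Every region meets $I$. Write $\kappa_C(W)=\kappa(W\mid I\cap C)$; this can only decrease when $C$ shrinks.

Take $q$ from Lemma 4.5, and put
$$p=2q+3,\qquad k=pq+p,\qquad \Omega=k+(2q+1)(t+2).$$
Let $a_1$ be a sufficiently large constant, $a_2=(\Omega+1)a_1$, and $a_3=(\Omega+1)a_2$.

**Definition 6.1.** A *configuration* consists of a region $C$, a chain $T_1\subset\dots\subset T_h$ of connected sets, and a family of connected sets called *guards*. Here $h\ge0$ and $T_0=\emptyset$. At most one guard is *special*, and the others are *ordinary*. We require the following.

1. The sets $C$, $T_h$, and the guards are pairwise anticomplete. For $1\le j<h$, the set $T_{j+1}\setminus T_j$ is anticomplete to $T_{j-1}$.
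2. Each guard $B$ comes with a set $W(B)\subseteq N(B)$. Every vertex of $N(C)$ belongs to $N(T_h)$ or to some $W(B)$.
3. We have $\kappa_C(W(B))\le a_1$ for ordinary guards, and $\kappa_C(W(B))\le a_2$ for the special guard. For $1\le j\le h$,
$$\kappa_C\bigl((N(C)\cap N(T_j))\setminus N(T_{j-1})\bigr)\le a_3 .$$
4. The *weight* is at most $\Omega$. An ordinary guard weighs $1$, a member of the chain weighs $2q+1$, and the special guard weighs $2q+2$.

The *potential* of a configuration is $2|C|$ plus its weight. Conditions (2)–(4) bound $\kappa_C(N(C))$ by a constant.

**Theorem 6.2.** *Let $C$ be the region of a configuration, with $|C|\ge2$. There is $X\subseteq C\setminus I$ of cost at most $a_1$ such that every component of $C\setminus X$ with at least two vertices lies in the region of a configuration of smaller potential.*

*Proof.* We use the first applicable case. In every case except Case 3, the weight decreases and the region does not grow.

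*Case 1: $h\ge t+3$.* Take $X=\emptyset$. If no vertex of $N(C)$ lies in $N(T_h)\setminus N(T_{h-1})$, remove $T_h$ from the chain.

Otherwise, let $u_0$ be such a vertex, and let $u_0u_1\cdots u_\ell$ be a shortest path from it to $T_2$ through $T_h$. By (1), the path meets each $T_j\setminus T_{j-1}$ with $2<j\le h$, so $\ell\ge t+2$.

Suppose some $w\in N(C)\cap N(T_2)$ has no neighbor in $Q=\{u_1,\dots,u_t\}$. Then
$$C\cup\{w\}\cup T_2\cup\{u_{t+2},\dots,u_\ell\}$$
contradicts Lemma 2.1 for the path $u_0\cdots u_{t+1}$. Hence $N(C)\cap N(T_2)\subseteq N(Q)$. Since $Q$ is anticomplete to $C$, we have $\kappa_C(N(Q))\le a_1$. We can thus remove $T_1$ from the chain.

*Case 2: there is a special guard and $h=0$.* Take $X=\emptyset$, and turn this guard into $T_1$. Condition (3) holds because $\kappa_C(N(C))\le\Omega a_2$.

*Case 3: there is no special guard, and there are fewer than $k$ ordinary guards.* Choose $z\in I\cap C$, and put $X=N(z)\cap C$. For each component of $C\setminus N[z]$, keep the chain and the guards, and add the ordinary guard $\{z\}$ with $W(\{z\})=N(z)$. The weight grows by one and is at most $\Omega$. The region shrinks, so the potential decreases.

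In each of the two remaining cases, we define *terminals*, an integer $e$, and a set $T^-$.

*Case 4: there is no special guard.* The terminals are the ordinary guards, of which there are at least $k$. Put $e=p$ and $T^-=T_h$.

*Case 5: there is a special guard and $h\ge1$.* The terminals are $T_h$ and the special guard. Put $e=2$ and $T^-=T_{h-1}$.

In both cases, let $\Gamma$ be the subgraph induced by $C$, the set $N(C)\setminus N(T^-)$, the guards, and the terminals. Call a connected set $D\subseteq C$ with $|D|\ge2$ *central* if no component of $\Gamma-N[D]$ contains $e$ terminals.

Apply Corollary 5.4 to the central sets, with $m=eq$, to obtain $X$. Let $D$ be a component of $C\setminus X$ with at least two vertices.

*Suppose $D$ is not central.* Let $B$ be a component of $\Gamma-N[D]$ containing $e$ terminals, and let $C'$ be the component of $C\setminus N[B]$ containing $D$. Since
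$$N(B)\cap C\subseteq N(D)\cap C\subseteq X,$$
the set $C'$ is a region. Every guard is either contained in $B$ or anticomplete to it. Remove the guards contained in $B$.

The set $W=(N(B)\cap N(C'))\setminus N(T_h)$ is covered by $X$ and the old sets $W(\cdot)$. It contains every vertex of $N(C')$ that is not covered by $N(T_h)$ or by the sets of the remaining guards.

- In Case 4, make $B$ the special guard, with $W(B)=W$. It is anticomplete to $T_h$, and $\kappa_{C'}(W)\le a_2$. The weight drops by at least $p-(2q+2)=1$.
- In Case 5, put $T_{h+1}=B$. By the definition of $\Gamma$, the set $B\setminus T_h$ is anticomplete to $T_{h-1}$. Also $\kappa_{C'}(W)\le a_3$. The special guard has disappeared, so the weight drops.

*Suppose $D$ is central.* There are then $m$ other central components $D_1,\dots,D_m$. Let $C'$ be the component of $C\setminus N[D_1\cup\dots\cup D_m]$ containing $D$. It is again a region.

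Let $Z$ consist of the vertices that lie in at least $q$ of the sets $N(D_i)$. Lemma 4.5, applied with the independent set $I\cap C'$, bounds $\kappa_{C'}(Z)$ by a constant. Add the $D_i$ as ordinary guards, with $W(D_i)=N(D_i)\cap(X\cup Z)$. By the choice of $a_1$, they satisfy (3). Their sets cover $Z$ and $N(C')\cap C$.

Call a terminal *attached* if it has a neighbor in $(N(C')\cap V(\Gamma))\setminus Z$. Suppose $e$ terminals are attached. These terminals, one such neighbor for each, and $C'$ form a connected set in $\Gamma$. It touches at most $e(q-1)<m$ of the $D_i$. This contradicts the centrality of the untouched ones.

Remove every unattached terminal, from the guards or from the top of the chain as appropriate. Its neighbors in $N(C')$ all lie in $Z\cup N(T^-)$, so (2) is preserved. In Case 4 we remove at least $k-p+1=m+1$ ordinary guards. In Case 5 we remove weight at least $2q+1=m+1$. The weight therefore drops in both cases. ∎

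### 6.2 The algorithm

*Proof of Theorem 1.1.* We may assume $t\ge5$. Number the vertices $1,\dots,n$ and scale the weights to integers. Replace the weight $w(v)$ by $2^{n+1}w(v)+2^v$. All weights are now positive, and distinct sets have distinct weights. The unique optimum $I$ is also optimal for the original weights.

For every region $A$, the set $I\cap A$ is the unique optimum of $G[A]$, because $A$ is anticomplete to $I\setminus A$.

There is a constant $\ell$ with the following property. For $C$ and $X$ as in Theorem 6.2, some set $\widehat X$ of complexity at most $\ell$ contains $N(C)\cup X$ and avoids $I\cap C$. Let $\mathcal X$ consist of $\emptyset$ and all sets of complexity at most $\ell$.

An *entry* is a component of $G-Y$ for some $Y\in\mathcal X$. For each entry $A$, the algorithm stores an independent set $S(A)\subseteq A$, initially a single vertex. In one round, it does the following.

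1. For each $Y\in\mathcal X$, form the independent set $S_Y$, the union of $S(A)$ over the components $A$ of $G-Y$.
2. For each entry $A$, replace $S(A)$ by the heaviest of $S(A)$ and the sets $S_Y\cap A$.

After $2n$ rounds, it returns the union of $S(A)$ over the components $A$ of $G$. The running time is polynomial.

We prove the following by induction on $\varphi$. After $\varphi$ rounds, $S(A)=I\cap A$ for every entry $A$ that is a region and lies in the region $C$ of a configuration of potential at most $\varphi$. Entries that are one-vertex regions are correct from the start, and a correct entry never changes.

Let $|C|\ge2$, and take $X$ and $\widehat X$ as above. Every component of $G-\widehat X$ meeting $C$ is a region contained in a component of $C\setminus X$. By Theorem 6.2 and induction, all these entries are correct before round $\varphi$. Hence $S_{\widehat X}\cap A\supseteq I\cap A$. By optimality, round $\varphi$ sets $S(A)=I\cap A$.

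Each component of $G$, with no guards and an empty chain, is a configuration of potential at most $2n$. The algorithm therefore returns $I$. ∎

## 7 $2C_5$-induced-minor-free graphs

*Proof of Theorem 1.3.* Under ETH, 3-Coloring on $N$-vertex graphs has no $2^{o(N)}$-time algorithm [21]. Given an instance with $N\ge2$, put $k=\lceil\sqrt N\rceil$. Partition its vertices into groups $0,\dots,k-1$, each of size at most $k$.

A *value* of a group is an assignment of three colors to its vertices. A *conflict* is a tuple $(i,a,j,b)$, with $i<j$, such that the values $a$ and $b$ improperly color the union of groups $i$ and $j$. The instance is 3-colorable if and only if values can be chosen without a conflict.

**Construction.** Put $L=2^k-1$. The *level* of a position $x\in\{1,\dots,2L\}$ is the exponent of $2$ in $\lceil x/2\rceil$.

Create a vertex $(f,x,a)$ for every conflict $f$, position $x$, and value $a$ of the group indexed by the level of $x$. The vertices with a given $f$ form a *row*. Two distinct vertices are adjacent if either:

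- they lie in the same row and their positions differ by at most one; or
- they have the same level and different values.

Call edges of the first kind *horizontal*, and all remaining edges *vertical*. Finally, for each conflict $f=(i,a,j,b)$, delete $(f,2^{i+1}-1,a)$ and $(f,2^{j+1},b)$. The resulting graph $G$ has $2^{O(k)}$ vertices.

**The independence number.** An independent set uses at most one value on each level. Fix a value for every level. In each row, the vertices with these values induce a path on $2L$ positions with at most two vertices missing, and different rows are anticomplete.

If at most one vertex is missing, the row has independence number $L$. Both are missing exactly when its conflict occurs. The three remaining pieces then have even orders, and the independence number is $L-1$. So $\alpha(G)$ equals $L$ times the number of conflicts if and only if the instance is 3-colorable.

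**The excluded induced minor.** Suppose $H_1$ and $H_2$ are anticomplete induced cycles of length at least five. The horizontal edges form an interval graph, so each cycle contains a vertical edge. Let $j$ be the least level of such an edge, and assume it belongs to $H_2$. Its ends dominate the whole of level $j$. Hence $H_1$ avoids that level, and all its vertical edges have level greater than $j$.

Deleting the vertical edges cuts $H_1$ into horizontal paths whose ends have level greater than $j$. Between any two multiples of $2^{j+1}$ lies an odd multiple of $2^j$. The two ends of each path therefore have the same value of $\lceil x/2\rceil$, so they are equal or horizontally adjacent. Since $H_1$ is induced, each path has at most two vertices. It follows that $H_1$ lies within one level.

A level induces a join of graphs of maximum degree at most one, one for each value. Such a graph is $P_4$-free, whereas $H_1$ contains an induced $P_4$. Thus $G$ is $2C_5$-induced-minor-free.

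An $n^{o(\log n)}$-time algorithm would now decide the instance in time $2^{o(k^2)}=2^{o(N)}$, contrary to ETH. ∎

Corollary 1.4 follows, since $2C_5$ is an induced minor of $sC_t$ whenever $s\ge2$ and $t\ge5$.

## 8 Concluding remarks

One family is missing from Corollary 1.4. It lies between the tractable case $sC_3$ and the hard case $2C_5$.

**Question 8.1.** Is MWIS solvable in polynomial time on $sC_4$-induced-minor-free graphs for every $s$?

The results of [14] for $W_4$ and $K_{2,q}$, together with Theorem 1.1, suggest two common generalizations.

**Question 8.2.** Is MWIS solvable in polynomial time on $H$-induced-minor-free graphs whenever $H$ is a wheel or a subdivision of $K_{2,q}$?

Finally, a quantitative version of Section 4 would be of interest.

**Question 8.3.** Can the exponent in Theorem 1.1 be bounded by a polynomial in $t$?
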